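\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}

\title{The infection time of two-neighbour bootstrap percolation\\ has no limit law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the infection time $\tau$ of the origin in two-neighbour bootstrap percolation on $\Z^2$ as the initial density $p$ tends to $0$. We determine the scale of its fluctuations up to a constant factor. It is the median of $\tau$ divided by $(2\log\frac1p)(2\log\log\frac1p)\cdots$, where the product runs over all iterated logarithms exceeding one. On this scale $\tau$ is tight and non-degenerate, yet no normalisation makes it converge to a non-degenerate law. We also find $\tau$ up to a factor $1+o(1)$ in terms of the critical length. These results come from a cascade of unboundedly many metastable transitions, each taking place among the droplets created by the previous one.
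\end{abstract}

\section{Introduction}
Bootstrap percolation is among the simplest systems displaying metastability. In the two-neighbour model, which goes back to Chalupa, Leath and Reich \cite{CLR}, each site of $\Z^2$ starts infected with probability $p$, and a site with at least two infected neighbours becomes infected at the next step. Van Enter \cite{vE} showed that the time $\tau$ at which the origin is infected is almost surely finite. Aizenman and Lebowitz \cite{AL} proved that $\log\tau$ has order $1/p$, and Holroyd \cite{Hol} that $p\log\tau\to\pi^2/18$. The order of the second term was found in \cite{GH,HM}, and Hartarsky and Teixeira \cite{HT} identified its constant, leaving an error $p^{-1/3+o(1)}$ in $\log\tau$. In another direction, the order of $\log\tau$ is known for all critical rules \cite{BDMS}, and Duminil-Copin and Hartarsky \cite{DH} extended Holroyd's theorem to all isotropic threshold rules with a convex symmetric neighbourhood.

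All these results concern the logarithm of $\tau$. A complete description of a metastable state also asks for the law of its lifetime. For supercritical threshold rules such laws were obtained by Gravner and Griffeath \cite{GG}: rare nuclei form a Poisson process, each grows linearly, and the origin is infected when this growth reaches it. Two-neighbour bootstrap percolation also has rare nuclei which grow linearly, so one might expect a similar limit theorem. The goal of this paper is to show that there is none, and to determine the true scale of the fluctuations.

\subsection{Two-neighbour bootstrap percolation}
Let $A=A_0\subset\Z^2$ contain each site independently with probability $p$, and set
\[A_{t+1}=A_t\cup\{x\in\Z^2:x\text{ has at least two nearest neighbours in }A_t\}.\]
The \emph{closure} of $A$ is $[A]=\bigcup_tA_t$. We write $\tau(x)=\min\{t:x\in A_t\}$ and $\tau=\tau(0)$, and $T=T(p)$ denotes a median of $\tau$. The \emph{critical length} $L_c=L_c(p)$ is the least $n$ such that $[A\cap\{1,\dots,n\}^2]=\{1,\dots,n\}^2$ with probability at least $1/2$. The $k$-fold iterated natural logarithm is denoted by $\log_k$.

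We also need one constant. Place independent Poisson processes of rate one on the lines $\R\times\{j\}$, $j\in\Z$. A walker moves along these lines at unit speed, and may jump instantly to a Poisson point lying one or two units directly above it. Let $V\in(0,\infty)$ be the largest asymptotic vertical speed it can achieve (see Lemma~\ref{lem:climb}).

\subsection{Main results}
Our main result is the following.
\begin{theorem}\label{th:main}
Let
\[w(p)=T(p)\prod_{k\ge1:\ \log_k(1/p)\ge1}\frac1{2\log_k(1/p)}.\]
\begin{enumerate}[label=(\arabic*)]
\item As $p\to0$, the variables $(\tau-T)/w$ are tight, and none of their subsequential limits in law is constant.
\item There are no functions $\alpha(p)\in\R$ and $\beta(p)>0$ such that $(\tau-\alpha)/\beta$ converges in law to a non-constant random variable as $p\to0$.
\end{enumerate}
\end{theorem}
The proof also locates the window.
\begin{theorem}\label{th:location}
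As $p\to0$, in probability,
\[\frac{p\sqrt{\log(1/p)}}{L_c(p)}\,\tau\longrightarrow\frac{\pi}{V\sqrt{12\log2}}.\]
\end{theorem}
We stress that we do not improve the known estimates on $L_c$ itself, and that we treat only the two-neighbour rule.

Let us describe the mechanism. Each nucleus grows into a square at a speed $v_1$ of order $p$. Two squares that touch fill their bounding rectangle at a speed of order one, which is instantaneous in comparison. Hence the squares themselves undergo bootstrap percolation, at a density $q$ which slowly increases. This second process has its own nuclei, of density about $e^{-\lambda/q}$, and they become relevant when $q$ has order $1/\log(1/v_1)$. They grow into much larger squares, at a speed $v_2$ of order $q$, and the story repeats. The squares of generation $k+1$ have speed of order $1/\log_k(1/p)$, and for $k\ge2$ their typical age is about $2\log_k(1/p)$ times smaller than in generation $k$. The cascade stops when the speed has order one. Each generation leaves a trace in the left tail of $\tau$, and these traces never settle as $p\to0$.

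Several ingredients have precedents. Balister, Bollob\'as and Smith \cite{BBS} determined the time needed to infect an entire large square up to a constant factor, in terms of a critical length. They showed that infection advances at a speed of order $p$ through regions without nuclei, and our chains in Section~\ref{sec:lower} are related to their waves. One round of bootstrap percolation among growing droplets, with the resulting logarithmic correction, appears in the work of Bollob\'as, Griffiths, Morris, Rolla and Smith \cite{BGMRS} on a stochastic nucleation and growth model. Proposition~\ref{prop:rate} adapts Holroyd's hierarchies \cite{Hol}, and we follow \cite{DH} in defining its constant by a variational problem which need not be solved. What is new is a renormalisation step that reproduces its own hypothesis, with errors small enough to be iterated an unbounded number of times.

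\subsection{Organisation of the paper}
Section~\ref{sec:setup} introduces media of random squares and the speed at which they can be crossed. Section~\ref{sec:rate} estimates their nucleation rate. In Section~\ref{sec:gen} we define generations and construct each from the previous one. The upper and lower bounds on infection times which justify the construction are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}. The theorems are deduced in Section~\ref{sec:proof}, and Section~\ref{sec:future} lists open problems.

\section{Setup}\label{sec:setup}
Throughout, $c$ and $C$ are positive absolute constants which may change from line to line, and the constants in $O(\cdot)$ and $\asymp$ are absolute. Distances are measured in the supremum norm $|\cdot|$. Squares, boxes and rectangles are closed and axis-parallel. The parameters $p$, $q$ and $v$ are always sufficiently small.

\subsection{Probabilistic tools}
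We use two correlation inequalities, both for $A$ and for marked Poisson processes. The \emph{Harris inequality} \cite{Har,MR} states that increasing events are positively correlated. The \emph{BK inequality} \cite{BK,vdB} states that increasing events depending on a bounded region occur with pairwise disjoint witness sets with probability at most the product of their probabilities. We also use \emph{McDiarmid's inequality} \cite{McD}: if changing one of $N$ independent variables changes a function by at most $d$, then the function differs from its mean by more than $s$ with probability at most $2\exp(-2s^2/(Nd^2))$.

\subsection{Random squares}
A \emph{medium} of density $q$ is a random collection of squares of one of three types. In \emph{type 1} the centres form a Poisson process of intensity $q$ and all sides equal $1$. In \emph{type 2} the centres are the same, and the sides are independent exponential variables of mean $1$. In \emph{type 0} we have $q=p$, and the squares are $x+[-1,1]^2$ for $x\in A$.

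For a finite family $Y$ of squares, let $R(Y)$ be the smallest rectangle containing them. The \emph{diameter} of $Y$ is the longest side of $R(Y)$. A region \emph{contains} $Y$ if it contains all the centres.
\begin{definition}[Spanning]
In types 1 and 2, a family is \emph{spanned} if it is a single square, or a disjoint union of two spanned families whose rectangles intersect. In type 0, it is spanned if the closure of its set of centres is a rectangle of sites.
\end{definition}
By the rectangles process \cite{AL,Hol}, a spanned family of type 0 with several members is also a disjoint union of two spanned families whose rectangles intersect. Induction gives the following in all three types.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $Y$ is spanned, the projection of $R(Y)$ on either axis is the union of the projections of its squares.
\item\label{S2} A spanned family of diameter at least $d$ has a spanned subfamily which either is a single square of side at least $d$, or has diameter in $[d,2d]$.
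\end{enumerate}

\begin{lemma}[Small families]\label{lem:small}
Consider a medium of density $q$.
\begin{enumerate}[label=(\arabic*)]
\item If $1\le d\le c/q$, a given box of side $b\ge1$ contains a spanned family of diameter at least $d$ with probability at most $Cb^2e^{-d/4}$.
\item The probability that $0\in R(Y)$ for some spanned $Y$ of diameter at most $c/q$ is at most $Cq$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Sigma$ be the sum of the sides of the squares centred in a given box of side $4d$. Then $\E e^{\Sigma/2}\le e^{Cqd^2}$, so for $1\le d\le c/q$,
\[\P(\Sigma\ge d)\le\frac{e^{Cqd^2}-1}{e^{d/2}-1}\le Cqd^2e^{-d/3}.\]
By \ref{S1}, the sides of a spanned family of diameter in $[d,2d]$ sum to at least $d$. Now (1) follows from \ref{S2} and a union bound. For (2), sum over dyadic $d$, and note that diameter less than $1$ requires a centre within distance $1$ of the origin.
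\end{proof}

We call a region \emph{$s$-rich} if, for every segment $I\times\{j\}$ of length $s$ in it with $j\in\frac12\Z$, some square of side at most $2$ has the abscissa of its centre in $I$ and its vertical projection containing $[j,j+\frac12]$, and if the same holds with the axes exchanged. This is an increasing event. For a box of side $b\ge s\ge C$ it fails with probability at most $Cb^2e^{-cqs}$.

\subsection{The speed constants}
A \emph{climb} from $(x_0,y_0)$ consists of a sequence of squares and a final abscissa. We require the bottom of each square to be no higher than the \emph{current height}, which is the maximum of $y_0$ and the tops of the preceding squares. If $x_1,\dots,x_j$ are the abscissae of the centres and $x_{j+1}$ is the final one, the \emph{length} of the climb is $\sum_{i=0}^j|x_{i+1}-x_i|$. Its \emph{rise} is the final height minus $y_0$. Climbs in the other three axis directions are defined by symmetry. Let $H_n^\pm$ be the least length of a climb from the origin with rise at least $n$ and with $\pm x_{j+1}\ge0$.

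\begin{lemma}[Climbing speed]\label{lem:climb}
There are $V_0(p),V_1,V_2\in[c,C]$ with the following property. In a medium of type $i$ and density $q$, for $n\ge C$, with probability at least $1-e^{-n^c}$ we have
\[|qH_n^\pm-n/V_i|\le n^{3/4},\]
and $H_n^\pm$ is attained using squares of side at most $n$. Moreover, $V=\lim_{p\to0}V_0(p)$ exists.
\end{lemma}
\begin{proof}
Replace each square by the vertical segment through its centre, and multiply abscissae by $q$. Types 1 and 2 then no longer depend on $q$. In type 0 we also allow $p=0$, meaning a Poisson process of rate one on each row. This is the model of the introduction. By monotonicity we may take $n$ to be an integer.

Let $m=\lceil n^{1/20}\rceil$. Define $\tilde H_n$ like $H_n^+$, but discarding segments longer than $m$ and allowing \emph{lifts}, which add $1$ to the current height and $m$ to the length. Then $\tilde H_n\le nm$. The segments centred in a given horizontal strip of unit height can all be replaced by $m+1$ lifts, performed when the first of them is used. At most $2n$ strips matter, so McDiarmid's inequality applies with $d=m(m+1)$. Furthermore, except with probability $e^{-cm}$, two things hold in $[-n^2,n^2]\times[0,n+1]$. No segment longer than $m$ meets this region, and every lift in it can be replaced by three round trips of length at most $m/3$ to short segments. In that case $\tilde H_n=H_n^+$. With $m_n=\E\tilde H_n$, symmetry thus gives
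\[\P\big(|H_n^\pm-m_n|>n^{2/3}\big)\le e^{-n^c}.\]

This bound holds simultaneously for polynomially many starting points. Concatenating two climbs, or cutting one where it crosses height $n$, we deduce that $m_{n+n'}=m_n+m_{n'}+O(n^{2/3})$ whenever $n\le n'\le2n$. Hence $\mu(n)=\lim_j2^{-j}m_{2^jn}$ exists, equals $m_n+O(n^{2/3})$, and satisfies $\mu(n+n')=\mu(n)+\mu(n')$ for such pairs. It follows that $\mu(n)=n\mu(1)$, and we set $V_i=1/\mu(1)$.

Each half unit of height can be gained by a round trip of bounded mean length, so $\mu(1)\le C$. For the converse bound in the three Poisson cases, consider climbs in which every segment increases the height, and weight them by $\exp(\text{rise}/2-\gamma\cdot\text{length})$, with no final move. Each additional segment multiplies the expected total weight by at most $C/\gamma$. For a large constant $\gamma$ this gives $\P(H_n^+\le n/(4\gamma))\le Ce^{-n/4}$, so $\mu(1)\ge c$. Finally, in type 0, for fixed $n$ the bounded variable $\tilde H_n$ converges in law as $p\to0$. Since $\mu(1)=m_n/n+O(n^{-1/3})$ uniformly in $p$, we obtain $V_0(p)\to V_0(0)$.
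\end{proof}

\section{The nucleation rate}\label{sec:rate}
In this section the medium has type 1 or 2. Let $F(q,d,b)$ be the probability that a box of side $b$ contains a spanned family of diameter at least $d$ when the density is $q$. For the rest of the paper, set
\[r=q^{-1}\log^2(1/q),\qquad b=q^{-20},\qquad f(q)=F(q,r,b)/b^2.\]
The function $f$ is continuous. We need to know precisely how it reacts to a tiny change of $q$. We first estimate $\log f$ with a power saving in the error, and then differentiate that estimate using convexity.

\subsection{The constants $\lambda_1$ and $\lambda_2$}
Consider intervals centred at a Poisson process of intensity $\mu$ on $\R$, with lengths distributed like the sides of the squares. Let $P_\mu(s)$ be the probability that they cover $[0,s]$.

\begin{lemma}[Covering]\label{lem:cover}
There is a non-increasing function $g$ with $0<g(\mu)\le-2\log(1-e^{-c\mu})$ such that the following holds with $K=C(\mu+1/\mu)^2$. We have $P_\mu(s)\ge e^{-g(\mu)s}/K$, and a union of $j$ disjoint intervals of total length $s$ is covered with probability at most $K^je^{-g(\mu)s}$.
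\end{lemma}
\begin{proof}
By the Harris inequality, $-\log P_\mu$ is subadditive. So $g(\mu)=-\lim_ss^{-1}\log P_\mu(s)$ exists and $P_\mu(s)\le e^{-g(\mu)s}$. Taking $s=1/2$ gives the upper bound on $g$. In type 1, sets at distance at least $1$ are covered independently, and both claims follow since $e^{g(\mu)}\le K$.

In type 2, let $J$ be the number of intervals covering a point $t$. It is Poisson with mean $\mu$. Given $J$, the covered sets to the left and right of $t$ are independent, and the $J$ intervals extend to each side by independent exponential lengths. Let $E$ be an increasing event of the covered set on one side. Only the longest extension matters, so $\P(E\mid J=j)\le\max(1,j)\,\P(E\mid J=1)$. By monotonicity, $\P(E\mid J=1)\le\P(E)/(1-e^{-\mu})$. Hence $\P(E\cap E')\le K\,\P(E)\P(E')$ for such events on opposite sides of $t$, which gives both claims. In either type $g>0$, because $P_\mu(s)\to0$ as $s\to\infty$.
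\end{proof}

\begin{definition}[Routes]
A \emph{route} is a sequence of moves in $(0,\infty)^2$. For $s>0$, one may move from $(\alpha,\beta)$ to $(\alpha+s,\beta)$ at cost $sg(\beta)$, or to $(\alpha,\beta+s)$ at cost $sg(\alpha)$. In type 2 one may also move to $(\alpha+s,\beta+s)$ at cost $s$. Let $\lambda(\zeta)$ be the infimum of the costs of routes from $(\zeta,\zeta)$ along which both coordinates tend to infinity. Let $\lambda=\lim_{\zeta\to0}\lambda(\zeta)$, written $\lambda_i$ in type $i$.
\end{definition}
The diagonal move represents a single very large square. Since $g$ is non-increasing, the same moves cost no more when started from a larger point. Doubling the two coordinates alternately shows that $\lambda<\infty$, that
\begin{equation}\label{eq:zeta}
0\le\lambda-\lambda(\zeta)\le C\zeta\log(1/\zeta)
\end{equation}
for small $\zeta$, and that any point with $\alpha+\beta\ge M\ge1$ can be joined to infinity at cost at most $Ce^{-cM}$. Leaving $(0,1]^2$ from a point near the origin has cost bounded below, so $\lambda>0$.

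\begin{lemma}\label{lem:lambda}
We have $\lambda_1=2\pi^2/3$.
\end{lemma}
\begin{proof}
Here covering means that consecutive Poisson points are at most $1$ apart. By renewal theory, $g=g(\mu)$ solves $\int_0^1\mu e^{(g-\mu)x}dx=1$. With $y=g-\mu$ and $\phi(y)=y/(e^y-1)$, this reads $\mu=\phi(y)$ and $g=\phi(-y)$. As $\phi$ is convex and decreasing, $g$ is convex. Its graph is symmetric about the diagonal, and $\int_0^1g=\frac12+\int_0^\infty\phi=\frac12+\frac{\pi^2}6$. Thus $\int_0^\infty g=\pi^2/3$, an integral which also appears in \cite{HLR}.

Staircases close to the diagonal give $\lambda_1\le2\int_0^\infty g$. For the converse, let $U$ be the symmetric function with $U(\alpha,\beta)=2\int_0^\beta g+(\alpha-\beta)g(\beta)$ for $\alpha\ge\beta$. By convexity, $\partial_\alpha U\le g(\beta)$ and $\partial_\beta U\le g(\alpha)$. So the cost of a route is at least the increase of $U$ along it.
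\end{proof}

\subsection{The probability of nucleation}
\begin{proposition}[Nucleation probability]\label{prop:rate}
For $x\in[q/2,2q]$, we have
\[\log F(x,r,b)=-\lambda/x+O(q^{-0.96}).\]
\end{proposition}
\begin{proof}
We only use that $r\asymp x^{-1}\log^2(1/x)$ and $b\asymp x^{-20}$, so we may assume $x=q$. The \emph{scaled} length of a segment is its length multiplied by $q$. Set $\zeta=q^{1/20}$, $\eta=\zeta^{10}$ and $M=qr/2$. For $\mu\in[\zeta,CM]$, Lemma~\ref{lem:cover} holds with $K=C\zeta^{-2}$.

\smallskip\noindent\textbf{Lower bound.} Take a route from $(\zeta,\zeta)$ of cost at most $\lambda+q$, and stop it when a coordinate reaches $2M$. Splitting moves if necessary, cut it into at most $CM/\zeta$ pieces, in each of which both coordinates increase by at most $\zeta$. Shift the route by $(\zeta,\zeta)$, and merge the moves of the same kind within each piece. The cost does not increase, and at most $CM/\zeta$ moves remain.

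Realise the new route by nested rectangles with these scaled dimensions, with their lower left corner at the centre of the box. A diagonal chain of squares gives a spanned family whose rectangle contains the first one, with probability at least $q^{C\zeta/q}$. A horizontal move is achieved if the squares centred in the current range of ordinates cover the new range of abscissae. Vertical moves are similar. A diagonal move by $s$ is achieved by one square at the corner, with probability at least $cqe^{-s/q}$. Squares centred outside the box meet the last rectangle with probability at most $e^{-q^{-2}}$. The Harris inequality and Lemma~\ref{lem:cover} give the lower bound.

\smallskip\noindent\textbf{Certificates.} For the upper bound we use two kinds of increasing events. A \emph{square certificate} states that the box contains a square of scaled side at least $s$, and has \emph{gain} $(s,s)$. For rectangles $R'\subset R$, the certificate $(R',R)$ states that, on each axis, the projections of the squares centred in $R$ cover the projection of $R$ minus that of $R'$. Its gain is the difference of the scaled dimensions of $R$ and $R'$.

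Let $\varphi$ denote the scaled semi-perimeter. Follow the construction of a spanned family of diameter at least $r$ from its single squares. Families with $\varphi(R)\ge\eta$ are called \emph{marked}. Each marked family will carry a rectangle $R'\subset R$ with $\varphi(R)-\varphi(R')<\eta$, and a list of certificates. To \emph{reset} it means to append $(R',R)$ to the list and put $R'=R$.
\begin{itemize}
\item A marked single square gets its square certificate, and $R'=R$.
\item When two unmarked families form a marked one, take $R'$ to be a corner of $R$, and reset.
\item When a marked family absorbs an unmarked one, reset if $\varphi(R)-\varphi(R')\ge\eta$.
\item When two marked families merge, first reset both. Then concatenate their lists, and put $R'=R$ for the union.
\end{itemize}
By \ref{S1}, each certificate $(R',R)$ is witnessed by the squares added since $R'$ was set. So the certificates in a list occur disjointly. Each $(R',R)$ has $\varphi(R)-\varphi(R')\le2\eta$, and the gains in a list add up to at least the scaled dimensions of its rectangle $R'$.

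Stop at the first list whose gains have coordinate sum at least $M$. If it consists of one square certificate, weaken this to $s=M/2$. Otherwise the sum is at most $2M+4\eta$. The first three rules each add at least $\eta$ to the sum, and the fourth is used less often than the first two together. So the list has at most $CM/\eta$ entries. We weaken each certificate by rounding all unscaled coordinates and lengths to integers, after which there are at most $\exp(CM\eta^{-1}\log(1/q))$ possible lists.

\smallskip\noindent\textbf{The probability of a certificate.} Let $R'$ have scaled dimensions $(\alpha,\beta)$ and let $(R',R)$ have gain $(s,t)$. Let $\omega$ be the infimum of the costs of routes from $(\alpha+\zeta,\beta+\zeta)$ which gain at least $(s,t)$. Call a square a \emph{corner square} if it meets the sets to be covered on both axes. Condition on the corner squares, say $j$ of them with total scaled side $z$. The remaining squares which help on the two axes form independent collections. By Lemma~\ref{lem:cover}, the conditional probability of the rounded certificate is at most
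\[q^{-C}K^{2j}\exp\Big(-\frac{g(\beta+\zeta)(s-z)^++g(\alpha+\zeta)(t-z)^+}q\Big)\le q^{-C}K^{2j}\exp\Big(\frac{\gamma z-(1-\zeta)\omega}q\Big),\]
where $\gamma=2g(\zeta)$ in type 1 and $\gamma=1-\zeta$ in type 2. If $\xi$ denotes the side of a square, the exponential formula for Poisson processes gives
\[\log\E\big[K^{2j}e^{\gamma z/q}\big]\le CqK^2\,\E\big[(\eta/q+\xi)^2e^{\gamma\xi}\big]\le C\zeta^{-8}\eta^2/q=C\zeta^2\eta/q.\]
So the certificate has probability at most $\exp(-(1-\zeta)\omega/q+C\zeta^2\eta/q)$. The same bound with $\omega=s$ holds for square certificates, which occur only in type 2.

Perform the routes of all certificates in a list one after another, starting from $(\zeta,\zeta)$. Each starts from a point at least as large as its own starting point, and the last ends with coordinate sum at least $M$. Hence the values $\omega$ sum to at least $\lambda(\zeta)-q$. The BK inequality, a union bound over lists and \eqref{eq:zeta} complete the proof.
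\end{proof}

A \emph{cell} is a box of side $5r$ with corners in $r\Z^2$. By \ref{S2}, if $d\le2r$, every spanned family of diameter at least $d$ has a spanned subfamily of diameter at least $d$ contained in a cell.

\begin{corollary}[Variation of the rate]\label{cor:rate}
For $|s|\le q\log^2(1/q)$, $d\in[r/2,2r]$ and $b'\in[b/2,2b]$,
\[F(qe^s,d,b')=b'^2f(q)\exp\big(\lambda s/q+O(q^{0.015})\big).\]
\end{corollary}
\begin{proof}
All the probabilities $F$ below are at most $e^{-c/q}$ by Lemma~\ref{lem:small}. Let $x=qe^s$, and cut the box into boxes of side $b_0=q^{-5}$. Each of these includes $c(b_0/r)^2$ disjoint cells, while its boundary meets at most $Cb_0/r$ cells. So families straddling a boundary contribute a relative error $O(r/b_0)$, and
\[F(x,d,b')=(1+O(q))(b'/b_0)^2F(x,d,b_0).\]
In an $(r/4)$-rich region, a spanned family of diameter at least $r/2$ can be extended, one square at a time, to diameter $2r$. By the Harris inequality, $F(x,r/2,b')\le(1+q)F(x,2r,b'+10r)$. Hence $F(x,d,b')/b'^2=(1+O(q))F(x,r,b)/b^2$, and it suffices to treat $d=r$ and $b'=b$.

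Enumerate the cells, intersected with the box. Let $G_i$ be the event that the $i$-th contains a spanned family of diameter at least $r$, while no earlier cell overlapping it does. Disjoint cells are independent, so $\tilde F(x)=\sum_i\P(G_i)$ equals $(1+O(q))F(x,r,b)$ for $x\in[q/2,2q]$. Each $G_i$ depends only on a box of side $15r$. Therefore $e^{225r^2x}\tilde F(x)$ is a power series in $x$ with non-negative coefficients, and
\[\psi(s)=\log\tilde F(qe^s)+225r^2qe^s\]
is convex. By Proposition~\ref{prop:rate}, $\psi(s)=-\lambda e^{-s}/q+225r^2qe^s+O(q^{-0.96})$ for $|s|\le1/2$. Bounding $\psi'$ between its left and right difference quotients with step $q^{0.02}$, we find
\[\frac{d}{ds}\log\tilde F(qe^s)=\frac{\lambda e^{-s}}q+O\big(q^{-0.98}\log^4(1/q)\big)\qquad(|s|\le1/4).\]
Integrating gives the result.
\end{proof}

\section{Generations}\label{sec:gen}
\subsection{The induction hypothesis}
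\begin{definition}[Generation]
A \emph{generation} of type $i\in\{1,2\}$ has a \emph{speed} $v$ and a \emph{time scale} $\sigma$. We put
\[\ell=\log(1/v),\qquad\e=v^{0.01},\qquad a=2v\sigma,\qquad B=[-100\sigma\ell,100\sigma\ell]^2,\]
and require $a\ge1/v$. We let $q$ be a small solution of $f(q)=4v^2$ for media of type $i$. The generation is a Poisson process of \emph{nuclei} $(y,s)\in\R^2\times\R$, together with two times $u<h$, as follows.
\begin{itemize}
\item In type 1, all nuclei have $s=0$ and their positions have intensity $q/a^2$. We set $u=\sigma$ and $h=2\sigma$.
\item In type 2, the intensity is $a^{-2}\sigma^{-1}e^{(s-t^\circ)/\sigma}\,dy\,ds$ for a further parameter $t^\circ$. We set $u=t^\circ+\sigma\log q$ and $h=t^\circ+\sigma\ell$.
\end{itemize}
The \emph{square} of $(y,s)$ at time $t\ge s$ is $y+[-v(t-s),v(t-s)]^2$.
\end{definition}
In units of $a$, the squares at time $u$ form a medium of type $i$ and density $q$. In type 2, the squares at any time $t$ form a medium of density $e^{(t-t^\circ)/\sigma}$. A family of nuclei whose squares are spanned at some time remains spanned later. By Proposition~\ref{prop:rate},
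\begin{equation}\label{eq:q}
\lambda_i/q=2\ell+O(q^{-0.96}).
\end{equation}

\begin{definition}[Description]
A generation, coupled with $A$, \emph{describes} the process if there is a set $N$ of sites in $B/2$ such that the following hold.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Every nucleus $(y,s)$ with $y\in B$ has $s\ge h-11\sigma\ell$. For all $t\in[s,h]$, the sites within distance $1$ of its square at time $t$ are infected by time $t+\e\sigma$.
\item\label{D2} Call $x$ \emph{attached} to $(y,s)$ if $|x-y|\le\e a$ and $s\le\tau(x)+\e\sigma$. For every $x\in N$ not attached to any nucleus and every axis direction $e$, there is $x'\in N$ such that $\theta=\tau(x)-\tau(x')>0$ and
\[|x-x'|\le\min\big(\e a,(1+\e)\theta\big),\qquad\langle x-x',e\rangle\le(1+\e)v\theta.\]
We call the passage from $x$ to $x'$ an \emph{$e$-step}.
\item\label{D3} If $\tau\le h$, then $0\in N$.
\end{enumerate}
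\end{definition}
In words, the squares really are infected, and any infection which matters can be traced back to a nucleus without exceeding the speed $v$ in a chosen direction. The next two propositions are the heart of the paper.

\begin{proposition}[First generation]\label{prop:first}
There is a generation of type 1, with $v=V_0(p)p$ and $q/a^2=(\log2+o(1))/L_c^2$, which describes the process with probability at least $1-Cv$.
\end{proposition}
\begin{proposition}[Next generation]\label{prop:next}
Consider a generation of type $i$ whose speed is smaller than a suitable absolute constant. On an enlarged probability space there is a generation of type 2 with
\[v'=V_iq,\qquad\sigma'=\begin{cases}\sigma/(4\ell)&\text{if }i=1,\\ \sigma/(2\ell)&\text{if }i=2,\end{cases}\]
such that the probability that the former describes the process and the latter does not is at most $Cv'$.
\end{proposition}

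We record one consequence of a description. For $t\le h$, let
\[N(t)=\{x\in N:|x|\le2(t-\tau(x))\}.\]
Steps from $N(t)$ stay in $N(t)$. Reveal its sites one by one in order of infection time, breaking ties arbitrarily, and join revealed sites at distance at most $2\e a$. A \emph{component} is a connected component at some stage of this procedure. Let $Y(\Gamma)$ be the family of nuclei to which some site of $\Gamma$ is attached.

\begin{lemma}[Components are spanned]\label{lem:comp}
Suppose the generation describes the process. Let $\Gamma$ be a component, and let $t'$ be its latest infection time. At time $t'+\e^{1/2}\sigma$, the family $Y(\Gamma)$ is spanned and its rectangle contains the $5\e a$-neighbourhood of $\Gamma$.
\end{lemma}
\begin{proof}
Starting from $z\in\Gamma$, take $e$-steps until reaching a site attached to some $(y,s)$. These steps stay in $\Gamma$, and $t'-s\le11\sigma\ell$. Therefore
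\[\langle z-y,e\rangle\le(1+\e)v(t'-s+\e\sigma)+\e a\le v(t'+\e^{1/2}\sigma-s)-5\e a.\]
Applying this to all four directions proves the second claim. The first follows by induction. Indeed, when a site $x$ is revealed, the components it joins have disjoint spanned families, and their rectangles contain $x$. So does the square of each further nucleus to which $x$ is attached.
\end{proof}

\subsection{Construction of the next generation}\label{sec:construct}
We now begin the proof of Proposition~\ref{prop:next}, which ends in Section~\ref{sec:chains}. Primes refer to the new generation. We divide all lengths and times by $a$, so that the lattice has mesh at most $v$ and speeds are unchanged. By \eqref{eq:q},
\[e^{-C/q}\le v\le\e\le e^{-c/q},\qquad\sigma=1/(2v),\qquad v'\asymp q,\qquad\sigma'\asymp q\sigma,\qquad a'\asymp q^2\sigma.\]
In particular, in lattice units, $a'\ge a\ge1/v'$. We call a quantity \emph{negligible} if it is at most $q^{-C}+C\e^{1/2}\sigma$. Such quantities are much smaller than $\e'a'$ and $\e'\sigma'$. With a large absolute constant $C_1\ge10$, set
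\[n=\lceil q^{-C_1}\rceil,\qquad W=10n/v',\qquad t^\pm=u\pm q^{1/2}\sigma.\]

Cover $B$ by a grid of \emph{tiles} of side $b$. A tile is \emph{born} at the first time it contains a spanned family of diameter at least $r$. The birth times are independent and identically distributed. Define $t^{\circ\prime}$ by $a'^{-2}e^{(u-t^{\circ\prime})/\sigma'}=\sigma^{-2}$, so that $t^{\circ\prime}=u+O(\sigma'\ell')$. Every $t\in[h'-12\sigma'\ell',h'+\sigma']$ satisfies $|t-u|\le C\sigma q\log(1/q)$. For such $t$, Corollary~\ref{cor:rate} and \eqref{eq:q} give
\begin{equation}\label{eq:birth}
\P(\text{a given tile is born by time }t)=b^2a'^{-2}\exp\big((t-t^{\circ\prime})/\sigma'+O(q^{0.015})\big).
\end{equation}
In type 2 we used that the density at time $t$ is $qe^{(t-u)/\sigma}$. In type 1 we first rescaled by the side $t/\sigma$, which makes the density $q(t/\sigma)^2$. This accounts for the two formulae for $\sigma'$.

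Let the new generation have parameters $v',\sigma',t^{\circ\prime}$. Independently for each tile, couple the time of its first new nucleus monotonically with its birth time.

\begin{lemma}[Good events]\label{lem:good}
With probability at least $1-q$, all of the following hold.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} No tile is born or has a new nucleus before $h'-11\sigma'\ell'$, and none has two new nuclei before $h'+\sigma'$. If the birth time of a tile or the time of its first new nucleus is at most $h'+\sigma'/2$, then these times differ by at most $\e'\sigma'/4$.
\item\label{G2} At time $h'+\sigma'$, no cell meeting the boundary of a tile contains a spanned family of diameter at least $r$. The $5W$-neighbourhood of every tile born by then is $(r/4)$-rich at time $t^-$.
\item\label{G3} From every point of $B$ with integer coordinates, in each axis direction, $H_n^\pm\le(1+q^{1/3})n/v'$ at time $t^-$, using squares of side at most $2n$. Moreover, $H_{n-2}^\pm\ge(1-q^{1/3})n/v'$ at time $t^+$.
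\item\label{G4} At time $t^+$, every polygonal line of length $S\ge n$ starting in $B$ passes within $\log^2(1/q)$ of at most $q^{1/3}S$ centres. Every cell meeting $B$ contains at most $q^{-2}$ centres. Every box of side $2W$ meeting $B$ contains at most $q^{-2}$ disjoint spanned families of diameter at least $\log^2(1/q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:birth}, the expected number of tiles born by time $t$ has order $q^{-6}e^{(t-t^{\circ\prime})/\sigma'}$, as does the number of new nuclei in tiles. This is $O(q^4)$ at time $h'-11\sigma'\ell'$, and $O(q^{-7})$ at time $h'+\sigma'$. Each tile contributes at most $e^{-c/q}$, and the coupled times differ by $O(q^{0.015}\sigma')$. This gives \ref{G1}.

As in Corollary~\ref{cor:rate}, the first part of \ref{G2} fails with probability $O(q^{-7}r/b)$. Birth and richness are increasing events, so by the Harris inequality the second part fails with probability at most $q^{-C}e^{-cqr}$.

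The area of $B$ is at most $e^{C/q}$. For \ref{G3} and \ref{G4} it therefore suffices to bound the failure probability at a given location by $e^{-cq^{-2}}$. By scaling, the climbing speed at the times $t^\pm$ is $(1+O(q^{1/2}))v'$. Thus Lemma~\ref{lem:climb} gives \ref{G3} when $C_1$ is large.

The neighbourhood of a polygonal line of length $S$ is covered by a connected set of at most $CS\sqrt q$ boxes from a grid of side $q^{-1/2}$. Given the first box there are at most $e^{CS\sqrt q}$ such sets, and each contains more than $q^{1/3}S$ centres with probability at most $\exp(-q^{1/3}S)$. The bound for cells is a Poisson tail estimate. Finally, by Lemma~\ref{lem:small}, a box of side $3W$ contains a spanned family of diameter at least $\log^2(1/q)$ with probability at most $1/2$, and the BK inequality gives the last claim.
\end{proof}
Until the end of Section~\ref{sec:chains}, we assume that \ref{G1}--\ref{G4} hold and that the old generation describes the process. By \ref{D1}, up to time $h$ the old squares centred in $B$ have side at most $11\ell=o(r)$.

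\section{Proof of the upper bound}\label{sec:upper}
In this section we prove \ref{D1} for the new generation. The point is that infection can follow a climb almost without delay. The next lemma is stated in lattice units.

\begin{lemma}[Following a climb]\label{lem:follow}
Let $I$ be an infected horizontal segment of sites. Consider a climb starting on $I$, with all its abscissae in the range of $I$, of length $S$ and rise $y$. Suppose it uses $j$ squares, each infected together with its $1$-neighbourhood. Then after $S+y+2j+2$ steps, all sites lying above $I$ by at most $y-|I|$ are infected.
\end{lemma}
\begin{proof}
For a site $z$ on or above $I$, let $\Delta(z)$ be the set of sites $z'$ on or above $I$ with $|z_1'-z_1|\le z_2-z_2'$. Suppose $\Delta(z)$ is infected. One step later $\Delta(z\pm e_1)$ is infected, since each of its new sites is in $I$ or has two neighbours in $\Delta(z)$. The same holds for $\Delta(z+e_2)$, provided that $z+e_2$ or $z+2e_2$ is infected. Rounding the climb to the lattice, we let the apex $z$ follow it.
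\end{proof}

Let $(y,s)$ be a new nucleus with $y\in B'$ and $s\le h'$. By \ref{G1}, we have $s\ge h'-11\sigma'\ell'$, and its tile is born by time $s+\e'\sigma'/4$. By \ref{D1}, the old squares of time $t^-$ centred in $B$ are infected by time $s$.

We first produce two long segments, within a negligible time after the birth. The birth is witnessed by a spanned family in a cell. It has at most $q^{-2}$ squares, which are infected after a delay $\e\sigma$. Two intersecting rectangles of sites fill their bounding rectangle in a time bounded by its semi-perimeter. So the rectangle of the family becomes infected, and it has a side of length at least $r$, say a horizontal one. By richness and Lemma~\ref{lem:follow}, a vertical segment $I$ of length $3W$ is then infected.

Starting from the middle of $I$, concatenate the climbs given by \ref{G3}, rounding each endpoint to a point with integer coordinates. Choose $H_n^+$ or $H_n^-$ each time so as to head back towards the middle of $I$. The resulting climb stays within the range of $I$. We do this both to the left and to the right. The lattice rounding in Lemma~\ref{lem:follow} is harmless, since each piece uses at most $q^{-C}$ squares. After a further time $\theta\le12\sigma'\ell'$, the row through the middle of $I$ is therefore infected on each side up to distance
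\[(1-2q^{1/3})v'\theta-q^{-C}.\]
After a negligible time this row has length $3W$, and the same argument produces a column growing at the same rate. Both pass within a negligible distance of $y$.

Given $t\in[s,h']$, take $\theta=t-s+\e'\sigma'/4$. The row and the column then cross, and both extend from $y$ beyond $v'(t-s)+v'\e'\sigma'/8$ on each side. They fill their bounding rectangle in time $O(v'\sigma'\ell')=o(\e'\sigma')$. This proves \ref{D1} for the new generation.

\section{Proof of the lower bound}\label{sec:lower}
\subsection{Tracing infections back}\label{sec:chains}
We next prove \ref{D2} and \ref{D3} for the new generation. The idea is to follow old steps backwards in time. They make almost no progress in the chosen direction, so progress can only come from crossing small clusters of old squares, and these crossings form a climb.

Reveal $N(h')$ as in Lemma~\ref{lem:comp}. Call a component \emph{large} if its diameter is at least $r$, and \emph{small} otherwise. Call a site large or small according to its component just after it is revealed. A large site is a \emph{root} if all the components it joins were small. We define $N'$ to be the set of large sites.

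By Lemma~\ref{lem:comp}, a root $z$ yields a spanned family of diameter at least $r$, contained in a nearby cell, at time $\tau(z)+\e^{1/2}\sigma$. By \ref{G2} a tile is born by then. So \ref{G1} gives a new nucleus $(y,s)$ with
\begin{equation}\label{eq:root}
|z-y|\le2b,\qquad h'-11\sigma'\ell'\le s\le\tau(z)+\e'\sigma'/2.
\end{equation}
Every large site $x$ is a root or is preceded by one. Hence $|x|\le2(h'-\tau(x))\le24\sigma'\ell'$, and $N'\subset B'/2$.

The \emph{island} of a small site is the last small component containing it. Two small sites within distance $2\e$ have the same island, so distinct islands $\Gamma$ have disjoint families $Y(\Gamma)$. By Lemma~\ref{lem:comp} and the choice of $t^+$, at time $t^+$ each such family is spanned, has diameter at most $2r$, and its rectangle $R_\Gamma$ contains the $q$-neighbourhood of $\Gamma$.

If $\tau\le h'$ and $0\notin N'$, then $0$ is a small site, and so lies in one of these rectangles. By Lemma~\ref{lem:small}, this has probability at most $Cq+Cr^2e^{-c/q}\le Cv'$. This settles \ref{D3}.

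\medskip\noindent\textbf{The chain.} Fix $x\in N'$. By symmetry we take $e$ to point upwards. We build a chain of sites starting at $x$, each with a \emph{clock}. The clock of a large site is the site itself. The clock of a small site is the large site whose appearance joined its island to a large component; it will exist for all sites of the chain. From the current site $z$ we move as follows.
\begin{enumerate}[label=(\roman*)]
\item If $z$ is large and not attached to an old nucleus, take an old $e$-step. Call this move \emph{free} if it leads to a large site.
\item If $z$ is small, let $z^*$ be its clock. If $z$ is large and attached to an old nucleus, let $z^*$ be the first large site attached to that nucleus. In both cases, abort if $z^*$ is a root. Otherwise move to a site within distance $2\e$ of $z^*$ which belonged to a large component before $z^*$ was revealed.
\end{enumerate}
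Clocks never advance in the revealing order, and after a move (ii) the clock strictly precedes $z^*$. So each island, and each nucleus in the second case of (ii), is used at most once. Every move has length at most $2r$.

Stop as soon as the total length $S$ of the chain reaches $2n/v'$, or the chain is at least $n$ below $x$. If it aborts earlier, then there is a root $z^*$ within a negligible distance of $x$ with $\tau(z^*)\le\tau(x)$. In that case $x$ is attached to a new nucleus by \eqref{eq:root}. Otherwise let $x'\in N'$ be the final clock, and let $\theta=\tau(x)-\tau(x')$. We show that $x'$ is a new $e$-step from $x$.

\medskip\noindent\textbf{Most moves are free.} We have $n\le S\le W/2$. If the family of an island $\Gamma$ has $j$ members and diameter $d$ at time $t^+$, give $\Gamma$ the weight $(j+2)(d+5)$. Give weight $1$ to each move (ii) from a large site. The total weight bounds the total length of the moves which are not free.

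Centres of families with $d<\log^2(1/q)$, and nuclei used in (ii), lie within $\log^2(1/q)$ of the chain. By \ref{G4}, there are at most $q^{-2}$ other families, each with $j\le q^{-2}$. So the total weight is at most
\begin{equation}\label{eq:weight}
Cq^{1/3}S\log^2(1/q)+Cq^{-4}r\le q^{1/4}S.
\end{equation}
The durations of the free moves sum to at most $\theta$. Hence $(1-q^{1/4})S\le(1+\e)\theta$. In particular $\theta>0$, and
\[|x-x'|\le S+2r\le\min\big(\e'a',(1+\e')\theta\big).\]

\medskip\noindent\textbf{The vertical speed.} By the stopping rule, $\langle x-x',e\rangle\le n+4r$. It therefore suffices to show that $\theta\ge(1-Cq^{1/4})n/v'$. We may assume $\theta<n/v'$. Then $S<2n/v'$, so the chain has descended by at least $n$.

The free moves descend by at most $2v\theta$ in total. Apart from the moves starting in islands, there are at most $S$ other moves, each of length at most $4\e$. Thus all moves not starting in islands descend by less than $q$ altogether.

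We now build a downward climb from $x$, among the squares of time $t^+$. It follows the abscissae of the chain. When the chain visits an island $\Gamma$, the climb descends to the bottom of $R_\Gamma$, unless it is already lower. By induction, the climb is never more than $q$ above the chain. So it arrives no higher than the top of $R_\Gamma$, and by \ref{S1} it can indeed descend through the squares of $Y(\Gamma)$. This detour is no longer than the weight of $\Gamma$.

By \eqref{eq:weight}, the climb has length at most $(1+q^{1/4})S$, and it descends by at least $n-1$. Rounding its starting point and applying \ref{G3}, we obtain
\[(1+q^{1/4})S+1\ge(1-q^{1/3})n/v'.\]
This gives the required bound on $\theta$, proves \ref{D2}, and completes the proof of Proposition~\ref{prop:next}.\qed

\subsection{Proof of Proposition~\ref{prop:first}}
We repeat the argument with the medium of type 0 in the role of the old generation. Primes refer to the generation being constructed. We work in lattice units, with $q=p$ and with $r$ and $b$ rounded up to integers. The old squares do not depend on time.

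A tile is born at time $0$ if it contains a spanned family of diameter at least $r$, and is never born otherwise. Write $1-e^{-\rho b^2}$ for the probability of birth. Lemma~\ref{lem:small} gives $\rho\le e^{-c/p}$. A square of any size is filled by its own infections with probability at least $e^{-C/p}$ \cite{AL}, so $\rho\ge e^{-C/p}$. Let $v'=V_0(p)p$, and choose $\sigma'$ so that $q'/a'^2=\rho$. Couple the new nuclei so that a tile contains one exactly when it is born. Take $B=2B'$. Powers of $1/p$ are negligible, $B$ has area at most $e^{C/p}$, and the expected number of born tiles is at most $p^{-3}$.

As in Lemma~\ref{lem:good}, with probability at least $1-p$ no tile has two nuclei and \ref{G2}--\ref{G4} hold. We may also assume that $A\cap B$ has no connected subset of diameter at least $r$, since this fails with probability at most $e^{C/p}(4p)^r$.

For \ref{D1}, the rectangle of sites witnessing a birth has a side of length at least $r-2$, and fills in at most $Cr^2$ steps. The proof of Lemma~\ref{lem:follow} applies with the apex kept one unit below the current height of the climb. Indeed, an initial infection in row $j$ lets the apex rise from row $j-2$ to row $j$. The rest of Section~\ref{sec:upper} is unchanged.

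For \ref{D2} and \ref{D3}, reveal the set $\{x:|x|\le2(h'-\tau(x))\}\subset B'/2$, using nearest-neighbour connectivity. A site is attached if it belongs to $A$. Any other site $x$ has two neighbours infected earlier. One of them satisfies $\langle x-x',e\rangle\le0$, and serves as the $e$-step. A component $\Gamma$ lies in the closure of $Y(\Gamma)=A\cap\Gamma$. That closure is connected, hence a rectangle, so $Y(\Gamma)$ is spanned and $R_\Gamma$ contains the $1$-neighbourhood of $\Gamma$. This replaces Lemma~\ref{lem:comp}.

No large site is attached, by our extra assumption. So the chain descends only when leaving an island, and then ends at most two rows below that island. Shifted up by one row, the chain therefore enters each island no higher than the top of $R_\Gamma$, and leaves it no lower than the bottom of $R_\Gamma$. This yields the downward climb, and the rest of Section~\ref{sec:chains} is unchanged.

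It remains to identify $\rho$. Consider $Q=\{1,\dots,m\}^2$ with $m\le C\rho^{-1/2}$. If $m<r$, then $Q$ fills with probability $o(1)$ by Lemma~\ref{lem:small}. If $m\ge r$ and $Q$ fills, it contains a spanned family of diameter at least $r$. Up to an event of probability $o(1)$, this happens exactly when $Q$ includes a born tile together with its $5W$-neighbourhood, and this neighbourhood is $(r/4)$-rich. Such a tile produces an infected segment of length at least $p^{-3}$. That segment fills $Q$, because with probability $1-o(1)$ every horizontal or vertical segment of that length in $Q$ meets $A$. So $Q$ fills with probability $1-e^{-\rho m^2}+o(1)$, uniformly in $m$, and $\rho L_c^2\to\log2$.\qed

\section{Proof of the main results}\label{sec:proof}
We first read off what one generation says about the law of $\tau$.
\begin{lemma}[Trace of a generation]\label{lem:trace}
Suppose a generation of type 2 describes the process with probability $1-O(v)$. Then
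\[\P(|\tau-t^\circ|>\sigma\ell)=O(v),\qquad\P(\tau\le t^\circ-z\sigma)\asymp e^{-z}\quad\text{for }2\log\ell\le z\le\ell/2.\]
\end{lemma}
\begin{proof}
Let $t=t^\circ-z\sigma$ with $2\log\ell\le z\le\ell$. On the event of description, $\tau\le t$ implies $0\in N(t)$. By Lemma~\ref{lem:comp}, the origin then lies in the rectangle of a spanned family contained in $B$, at time $t+\e^{1/2}\sigma$. The density at that time is at most $2e^{-z}\le2\ell^{-2}$. So Lemma~\ref{lem:small} gives
\[\P(\tau\le t)\le O(v)+Ce^{-z}+C(\ell/v)^2e^{-c\ell^2}=O(v+e^{-z}).\]
Conversely, at density $x$ the origin is covered by a square centred within distance $a$ with probability at least $1-e^{-cx}$. By \ref{D1}, we obtain $\P(\tau\le t)\ge ce^{-z}-O(v)$ and $\P(\tau>h)\le e^{-c/v}+O(v)$.
\end{proof}

Fix a sufficiently small absolute constant $v_*$. Starting from Proposition~\ref{prop:first}, apply Proposition~\ref{prop:next} repeatedly, and let $k_*$ be the largest index such that $v_1,\dots,v_{k_*}\le v_*$. Since $v_{k+1}\asymp1/\ell_k$, we have $\ell_{k+1}=\log\ell_k+O(1)$. Taking logarithms contracts errors, so
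\begin{equation}\label{eq:ell}
\ell_k=\log_k(1/p)+O(1)\quad\text{uniformly for }k\le k_*,\qquad\log(1/v_*)\le\ell_{k_*}\le C/v_*.
\end{equation}
Generation $k$ fails to describe the process with probability at most $C\sum_{j\le k}v_j\le2Cv_k$. Hence Lemma~\ref{lem:trace} applies, with uniform constants, to all $2\le k\le k_*$. In particular,
\begin{equation}\label{eq:tail}
\P(|\tau-T|>2\sigma_k\ell_k)\le Cv_k\qquad(2\le k\le k_*).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:location}]
We have $t_2^\circ=\sigma_1+O(\sigma_2\ell_2)$ and $\sigma_2\ell_2=o(\sigma_1)$. So $\tau/\sigma_1\to1$ in probability by Lemma~\ref{lem:trace}. By Proposition~\ref{prop:first}, Lemmas~\ref{lem:climb} and~\ref{lem:lambda}, and \eqref{eq:q},
\[\sigma_1=\frac{a_1}{2v_1}\sim\frac{L_c}{2Vp}\sqrt{\frac{q_1}{\log2}},\qquad q_1\sim\frac{\pi^2}{3\log(1/p)}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
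By Proposition~\ref{prop:next},
\[\sigma_{k_*}=\frac{\sigma_1}2\prod_{k<k_*}\frac1{2\ell_k}.\]
Now $T\sim\sigma_1$, the sum of $1/\ell_k$ over $k\le k_*$ is bounded, and the product of the factors in $w$ with $k\ge k_*$ is bounded above and below. So \eqref{eq:ell} gives $\sigma_{k_*}\asymp w$.

\smallskip\noindent\textbf{Part (1).} Apply \eqref{eq:tail} with $k=k_*-j$. For fixed $j$, the ratio $\sigma_k\ell_k/\sigma_{k_*}$ is bounded as $p\to0$, while $v_k\to0$ as $j\to\infty$, uniformly in $p$. This proves tightness. Lemma~\ref{lem:trace} for $k=k_*$ shows that the events
\[\tau\le t_k^\circ-\sigma_k\ell_k/2\qquad\text{and}\qquad\tau>t_k^\circ-2\sigma_k\log\ell_k\]
both have probability bounded away from zero. The two thresholds differ by at least $\sigma_{k_*}$, so no subsequential limit is constant.

\smallskip\noindent\textbf{Part (2).} Let $Q_p$ be the quantile function of $\tau$, and set $D_p(z)=Q_p(e^{-z})-Q_p(e^{-2z})$. By Lemma~\ref{lem:trace}, for $2\le k\le k_*$,
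\begin{equation}\label{eq:D}
D_p(z)=\sigma_k(z+O(1))\qquad\text{whenever }3\log\ell_k\le z\le\ell_k/6.
\end{equation}
Suppose $(\tau-\alpha)/\beta$ converges to a non-constant variable. Then $\beta=O(w)$ by tightness. Fix a large $z$ such that the quantile function of the limit is continuous at $e^{-z},e^{-2z},e^{-100z}$ and $e^{-200z}$. Then $D_p(z)/\beta$ and $D_p(100z)/\beta$ have finite limits as $p\to0$.

First let $p\to0$ along the sequence defined by $\log_k(1/p)=1000z$, $k\to\infty$. By \eqref{eq:ell}, we have $k\le k_*$, and \eqref{eq:D} applies to both $z$ and $100z$ with this $k$. Thus $D_p(z)\ge\sigma_{k_*}$, so the first limit is positive. Consequently $D_p(100z)/D_p(z)$ converges as $p\to0$, and its limit is at most $200$.

Now take instead the sequence defined by $\log_k(1/p)=10z$. Here \eqref{eq:D} applies to $z$ with index $k$, and to $100z$ with index $k-1$. Therefore
\[\frac{D_p(100z)}{D_p(z)}\ge\frac{\sigma_{k-1}}{\sigma_k}=2\ell_{k-1}\ge e^{10z}>200,\]
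which is a contradiction.
\end{proof}

\section{Future directions}\label{sec:future}
After the first generation, the cascade retains almost nothing of the initial condition. It is driven by the contrast between slow flat sides and fast concave corners, which is common to all isotropic rules. We therefore expect the same behaviour throughout the class of threshold rules treated in \cite{DH}.
\begin{conjecture}
Theorem~\ref{th:main} holds for every isotropic threshold rule with a convex symmetric neighbourhood. If the rule has difficulty $\alpha$, then $\tau p^\alpha\sqrt{\log(1/p)}/L_c$ converges in probability to a positive constant, where $L_c$ is the critical length on the torus.
\end{conjecture}
Our argument uses two features of the two-neighbour rule which would have to be replaced: closed connected sets are rectangles, and the advance of a side reduces to a first passage problem.

It would also be interesting to describe the subsequential limits. We expect $(\tau-T)/w$ to converge along each sequence defined by $\log_k(1/p)=z$, $k\to\infty$, to a law depending on $z$ only through its orbit under the exponential function. Finally, Theorem~\ref{th:location} reduces the asymptotics of $\tau$ to those of $L_c$. Determining the latter up to a factor $1+o(1)$ lies beyond the present methods.

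\begin{thebibliography}{99}\small
\bibitem{AL} M. Aizenman and J. L. Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.
\bibitem{BBS} P. Balister, B. Bollob\'as and P. Smith, \emph{The time of bootstrap percolation in two dimensions}, Probab. Theory Related Fields \textbf{166} (2016), 321--364.
\bibitem{BDMS} B. Bollob\'as, H. Duminil-Copin, R. Morris and P. Smith, \emph{Universality for two-dimensional critical cellular automata}, Proc. Lond. Math. Soc. \textbf{126} (2023), 620--703.
\bibitem{BGMRS} B. Bollob\'as, S. Griffiths, R. Morris, L. Rolla and P. Smith, \emph{Nucleation and growth in two dimensions}, Random Structures Algorithms \textbf{56} (2020), 63--96.
\bibitem{CLR} J. Chalupa, P. L. Leath and G. R. Reich, \emph{Bootstrap percolation on a Bethe lattice}, J. Phys. C \textbf{12} (1979), L31--L35.
\bibitem{DH} H. Duminil-Copin and I. Hartarsky, \emph{Sharp metastability transition for two-dimensional bootstrap percolation with symmetric isotropic threshold rules}, arXiv:2303.13920.
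\bibitem{GG} J. Gravner and D. Griffeath, \emph{First passage times for threshold growth dynamics on $\Z^2$}, Ann. Probab. \textbf{24} (1996), 1752--1778.
\bibitem{GH} J. Gravner and A. E. Holroyd, \emph{Slow convergence in bootstrap percolation}, Ann. Appl. Probab. \textbf{18} (2008), 909--928.
\bibitem{Har} T. E. Harris, \emph{A lower bound for the critical probability in a certain percolation process}, Math. Proc. Camb. Phil. Soc. \textbf{56} (1960), 13--20.
\bibitem{HM} I. Hartarsky and R. Morris, \emph{The second term for two-neighbour bootstrap percolation in two dimensions}, Trans. Amer. Math. Soc. \textbf{372} (2019), 6465--6505.
\bibitem{HT} I. Hartarsky and A. Teixeira, \emph{Bootstrap percolation is local}, arXiv:2404.07903.
\bibitem{Hol} A. E. Holroyd, \emph{Sharp metastability threshold for two-dimensional bootstrap percolation}, Probab. Theory Related Fields \textbf{125} (2003), 195--224.
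\bibitem{HLR} A. E. Holroyd, T. M. Liggett and D. Romik, \emph{Integrals, partitions, and cellular automata}, Trans. Amer. Math. Soc. \textbf{356} (2004), 3349--3368.
\bibitem{McD} C. McDiarmid, \emph{On the method of bounded differences}, Surveys in Combinatorics 1989, Cambridge Univ. Press, 148--188.
\bibitem{MR} R. Meester and R. Roy, \emph{Continuum percolation}, Cambridge Univ. Press, 1996.
\bibitem{vdB} J. van den Berg, \emph{A note on disjoint-occurrence inequalities for marked Poisson point processes}, J. Appl. Probab. \textbf{33} (1996), 420--426.
\bibitem{BK} J. van den Berg and H. Kesten, \emph{Inequalities with applications to percolation and reliability}, J. Appl. Probab. \textbf{22} (1985), 556--569.
\bibitem{vE} A. C. D. van Enter, \emph{Proof of Straley's argument for bootstrap percolation}, J. Stat. Phys. \textbf{48} (1987), 943--945.
\end{thebibliography}
\end{document}
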